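\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}

\newcommand{\defi}[1]{{\bf\upshape\sffamily #1}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bO}{\mathbf{O}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\GL}{\mathbf{GL}}
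\newcommand{\rU}{\mathrm{U}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}

\title[Jacobi--Trudi structures over arbitrary quadrics]{Jacobi--Trudi structures and Betti tables over arbitrary quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a functorial Jacobi--Trudi structure on the coordinate ring of a quadric of any rank, and on its orthosymplectic analogues. This extends a theorem of Sam and VandeBogert for nondegenerate quadrics in an odd number of variables. We give sharp limits on the symmetry of such structures, and we show that their orthosymplectic conjecture is false as stated but true after a change of parity. As an application, we prove the Boij--S\"oderberg decomposition theorem for all finitely generated graded modules over every quadric hypersurface ring in characteristic $0$.
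\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns Schur modules over quadric hypersurface rings and their consequences for free resolutions. Our starting point is the main theorem of Sam and VandeBogert \cite{SV1}. Let $V$ be an orthogonal space of odd dimension and let $A$ be the coordinate ring of its quadric cone. For each $n$ they construct a representation of $\bO(V)\times\GL_n$ whose weight spaces are the tensor products $A_{\lambda_1}\otimes\cdots\otimes A_{\lambda_n}$. Such a family is called a \defi{Jacobi--Trudi structure}, because its $\GL_n$-multiplicity spaces realize the Jacobi--Trudi determinants of $A$. In \cite{SV2} they use it to build pure free resolutions over quadrics of odd rank, as a step towards a Boij--S\"oderberg theory for quadrics. Their theorem fails in even dimension, and its orthosymplectic version is left as a conjecture.

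We show that the parity of the rank restricts the symmetry of a Jacobi--Trudi structure, but not its existence. Let $V$ be a finite-dimensional superspace with a supersymmetric bilinear form $(-,-)$, possibly degenerate. Let $q\in S^2(V^*)$ be the corresponding quadric and set $A=S^\bullet(V^*)/(q)$. For a vector space $E$, consider the Lie superalgebra
\[
\fg_{V,E}=(V\otimes E)\oplus\textstyle\bigwedge^2E,\qquad [x\otimes e,\,y\otimes e']=2(x,y)\,e\wedge e',
\]
in which $\bigwedge^2E$ is central. Up to scaling, this is the algebra used in \cite{SV1}. We make one further choice: a nonzero graded subspace $W\subseteq V$ on which the form is nondegenerate. The inverse form on $W$ gives an inclusion $S^2E\subset S^2(W\otimes E)\subset\rU(\fg_{V,E})$, and we put
\[
Z_{V,W,E}=\rU(\fg_{V,E})\big/\,\rU(\fg_{V,E})\cdot S^2E .
\]
Write $S=\bigoplus_kS^k$ for the symmetric algebra, viewed as an algebra in the category of polynomial functors.

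\begin{thmA}
Suppose that $\dim W$ is odd, and let $G$ be the (super)group of isometries of $V$ that preserve $W$.
\begin{enumerate}
\item For every $n>0$ and every weight $\lambda$, there is a $G$-equivariant isomorphism
\[
(Z_{V,W,\bC^n})_\lambda\cong(A_{\lambda_1}\otimes\cdots\otimes A_{\lambda_n})^*.
\]
If $W=V$, then each $A_k$ is self-dual.
\item There is an exact functor $\Phi$ from polynomial functors to $G$-representations with $[\Phi(\bS_\lambda)]=\det([A_{\lambda_i-i+j}])$. It takes graded $S$-modules to graded $A$-modules, and $\Phi(S\otimes F)\cong A\otimes\Phi(F)$ as $A$-modules for every polynomial functor $F$.
\end{enumerate}
\end{thmA}

Any non-isotropic line can serve as $W$, so the theorem applies to \emph{every} nonzero quadric on an ordinary vector space. When $W=V$ is purely even, it recovers the main theorem of \cite{SV1}; the character coincidence stated there follows because $A$ and $S^\bullet(\bC^{2m|1})$ have the same character when $\dim V=2m+1$. When $W=V$ has dimension $1|2m$, it settles the conjecture in \cite[\S7.2]{SV1}, which turns out to need a correction (Corollary~\ref{cor:conj}).

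In even dimension the group $G$ is smaller than the full isometry group. This loss cannot be avoided.

\begin{thmB}
Suppose that the form on $V$ is nondegenerate and that $V_{\bar0}\neq0$.
\begin{enumerate}
\item For a torus $T\subseteq\bO(V_{\bar0})$, the ring $A$ has a $T$-equivariant Jacobi--Trudi structure if and only if $T$ fixes a nonzero vector of $V_{\bar0}$. It has an $\mathbf{OSp}(V)$-equivariant one if and only if $\dim V$ is odd.
\item Let $V$ be purely even of dimension $2m$. An $\bO(V)\times\GL_n$-representation with weight spaces $A_{\lambda_1}\otimes\cdots\otimes A_{\lambda_n}$ exists if and only if $n\le m$, and then $Z_{V,V,\bC^n}$ is one.
\end{enumerate}
\end{thmB}

The range $n<m$ in (2) is treated in \cite[Proposition 5.12]{SV2}.

Theorem A gives pure resolutions over quadrics of all ranks. It also gives inequalities on Betti numbers, and these are strong enough to determine the whole cone of Betti tables.

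\begin{thmC}
Let $A=\bC[x_0,\dots,x_r]/(q)$, where $r\ge1$ and $q$ is a nonzero quadric of any rank. For all integers $d_0<\cdots<d_r$ there exist:
\begin{enumerate}
\item[(a)] for each $0\le c\le r$, a Cohen--Macaulay module of codimension $c$ with a finite pure resolution in degrees $(d_0,\dots,d_c)$;
\item[(b)] a module of finite length with an infinite pure resolution in degrees
\[(d_0,\dots,d_r,d_r+1,d_r+2,\dots),\]
whose ranks are constant from the $r$th term on.
\end{enumerate}
The Betti tables of these modules span the extremal rays of the cone of Betti tables over $A$. The Betti table of every finitely generated graded $A$-module is uniquely a finite positive rational combination of such tables along a chain, for the partial order of \S\ref{ss:pure}.
\end{thmC}

Over polynomial rings the corresponding statement was conjectured by Boij and S\"oderberg \cite{BS1} and proved in \cite{EFW,ES,BS2}. For quadrics, the case $r=1$ is due to Berkesch, Burke, Erman and Gibbons \cite{BBEG}, and finite length modules over a smooth conic are covered by Kummini and Sam \cite{KuS}. Bounded complexes are treated in \cite{EE}, and finite length modules with pure resolutions are constructed for odd rank in \cite{SV2}. To our knowledge the decomposition theorem is new for all $r\ge3$, even in odd rank.

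We now outline the proofs. The generators of the left ideal span a Lie algebra over $S^\bullet(\bigwedge^2E)$, and we study its Chevalley--Eilenberg complex with coefficients in $\rU(\fg_{V,E})$. For $\dim V=1$ this complex was introduced, and proved acyclic, by Kapranov and Serganova \cite{KaS}. Our main new step is to reduce it modulo $2$. All commutators then vanish, and we are left with a Koszul complex. If $\dim W$ is odd, it is the Koszul complex of a visibly regular sequence. This argument is independent of \cite{SV1} and needs no highest weight theory, which is why it applies to superspaces and to degenerate forms.

For Theorem C we apply $\Phi$ to two families of complexes of free $S$-modules. The resolutions of Eisenbud, Fl\o ystad and Weyman \cite{EFW} give pure resolutions, as proposed in \cite{SV2}. The complexes that compute the cohomology of homogeneous bundles on projective space give analogues of the Eisenbud--Schreyer functionals \cite{ES,EE} that take infinite resolutions into account. We then run the greedy algorithm of \cite{BS1}, and reach modules of positive dimension by a limit in the spirit of \cite{BS2}.

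\medskip
\noindent{\bf Organization.} In \S\ref{sec:prelim} we collect the facts we need about polynomial functors. Theorem A is proved in \S\ref{sec:Z}. In \S\ref{sec:sym} we prove Theorem B and discuss the orthosymplectic conjecture. Theorem C is proved in \S\ref{sec:betti}. In \S\ref{sec:loose} we extend the construction to some complete intersections and say what remains open.

\section{Preliminaries}\label{sec:prelim}

\subsection{Polynomial functors}

We work over $\bC$, and use the sign rule for superspaces. Bilinear forms are even. Dimensions and characters count even and odd parts alike, and $\Pi$ denotes change of parity.

A polynomial functor is a direct sum of Schur functors $\bS_\lambda$; see \cite{SS} for the following facts. If $F$ has degree $d$, let $F^{(d)}$ be the weight space $F(\bC^d)_{(1^d)}$, a representation of the symmetric group $\fS_d$. The functor $F\mapsto F^{(d)}$ is exact and turns tensor products into induction products. Let $\lambda=(\lambda_1,\dots,\lambda_n)$ be a weight of size $d$, with Young subgroup $\fS_\lambda$. The map $\bC^d\to\bC^n$ that sends the $a$th block of $\lambda_a$ basis vectors to $e_a$ induces an isomorphism
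\begin{equation}\label{eq:polar}
(F^{(d)})^{\fS_\lambda}\xrightarrow{\ \sim\ }F(\bC^n)_\lambda .
\end{equation}
Exactness in degree $d$ can be tested on any one space of dimension at least $d$. Polynomial functors can also be evaluated on superspaces, and $\bS_\lambda(\Pi E)\cong\bS_{\lambda^T}(E)$ up to parity. We grade $S$-modules by polynomial degree, allowing an overall shift.

\subsection{Jacobi--Trudi determinants}

For a graded representation $A$ of a group $G$, put $s^A_\lambda=\det([A_{\lambda_i-i+j}])$ and $e^A_k=s^A_{(1^k)}$. Suppose that a $G\times\GL_n$-representation has weight spaces $A_{\lambda_1}\otimes\cdots\otimes A_{\lambda_n}$. Then its $\bS_\lambda(\bC^n)$-multiplicity space has class $s^A_\lambda$ whenever $\ell(\lambda)\le n$, so $s^A_\lambda$ is an actual character. This is the only property of Jacobi--Trudi structures that our non-existence results use.

If $\sum_k[A_k]u^k=\prod_{j=1}^b(1+y_ju)\big/\prod_{i=1}^a(1-x_iu)$, then $s^A_\lambda$ is the hook Schur function $s_\lambda(x|y)$. We need two facts from \cite[\S6]{BR}. First, $s_\lambda(1^a|1^b)\ne0$ if and only if $\lambda_{a+1}\le b$. Second, if $\lambda$ consists of the rectangle $(b^a)$ with $\mu$ attached on the right and $\nu^T$ attached below, then
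\begin{equation}\label{eq:factor}
s_\lambda(x|y)=s_\mu(x)\,s_\nu(y)\prod_{i,j}(x_i+y_j).
\end{equation}

\subsection{Two complexes of free $S$-modules}

A \defi{degree sequence} is a strictly increasing sequence of integers $\bd=(d_0,d_1,\dots)$ such that $d_i-i$ is eventually constant. We denote the constant by $\rho(\bd)$.

\begin{proposition}[{\cite[Theorem 3.2]{EFW}}]\label{prop:EFW}
Let $\bd$ be a degree sequence and $\rho=\rho(\bd)$. For $i\ge0$ define a partition $\alpha(i)$ by
\[
\alpha(i)_j=\rho+j-d_{j-1}\quad(j\le i),\qquad \alpha(i)_j=\rho+j-d_j\quad(j>i).
\]
There is an acyclic complex of graded free $S$-modules whose $i$th term is $S\otimes\bS_{\alpha(i)}$, generated in degree $d_i$, and whose $\rH_0$ vanishes in degrees greater than $\rho$.
\end{proposition}

The cited theorem is stated for a fixed vector space. Its differentials are Pieri maps, which are natural, so the version above follows by taking the dimension large.

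\begin{proposition}\label{prop:bott}
Let $g_1<g_2<\cdots$ be integers with $g_i=a+i$ for $i\gg0$. Put $g_0=-\infty$ and $\lambda_i=a+i-g_i$. There is a bounded complex $\bB^0\to\bB^1\to\cdots$ of graded free $S$-modules, with $\bB^k=S\otimes\bS_{\lambda/(1^k)}$ generated in degree $-a-k$, such that
\[
\rH^k(\bB)_{-j}=\begin{cases}\bS_{(\lambda_1-1,\dots,\lambda_k-1,\;a+k-j,\;\lambda_{k+1},\lambda_{k+2},\dots)}&\text{if } g_k<j<g_{k+1},\\0&\text{otherwise.}\end{cases}
\]
\end{proposition}

\begin{proof}
Let $\bB$ be the Schur complex \cite[\S2.4]{W} of shape $\lambda$ on the multiplication map $S(E)\otimes E\to S(E)$, with source in cohomological degree $0$. Its piece of degree $-j$ has terms $S^{a-j+k}E\otimes\bS_{\lambda/(1^k)}E$. On the projective space of rank one quotients of $E$, the multiplication map becomes the surjection $E\otimes\mathcal O\to\mathcal O(1)$, with kernel $\mathcal R$. Hence $\bB$ sheafifies to a right resolution of a twist of $\bS_\lambda\mathcal R$. For fixed $j$ and large $\dim E$, the bundles $\mathcal O(a-j+k)$ have no higher cohomology, so $\rH^k(\bB)_{-j}=\rH^k(\bS_\lambda\mathcal R\otimes\mathcal O(a-j))$. Now apply Bott's theorem \cite[Corollary 4.1.9]{W} to the weight $(a-j,\lambda_1,\lambda_2,\dots)$. It is singular exactly when $a-j=\lambda_i-i$ for some $i$, that is, when $j=g_i$. If $g_k<j<g_{k+1}$, then $k$ exchanges turn it into the stated partition.
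\end{proof}

\section{The modules $Z_{V,W,E}$}\label{sec:Z}

Fix $V$ and $W$ as in the introduction, and let $t=\dim W_{\bar0}-\dim W_{\bar1}$. Since $W_{\bar1}$ is symplectic, $t$, $\dim W$ and $\dim W_{\bar0}$ all have the same parity. Let $E$ have basis $e_1,\dots,e_n$. We abbreviate
\[
\rU=\rU(\fg_{V,E}),\quad Z=Z_{V,W,E},\quad x(a)=x\otimes e_a,\quad z_{ab}=e_a\wedge e_b,\quad P=S^\bullet(\textstyle\bigwedge^2E).
\]
Thus $[x(a),y(b)]=2(x,y)z_{ab}$, and $P$ is central in $\rU$.

\subsection{A Chevalley--Eilenberg complex}

Choose homogeneous bases $w_i$ and $w^i$ of $W$ with $(w^i,w_j)=\delta_{ij}$. The tensor $\sum_iw_i\otimes w^i$ is $G$-invariant and equals $\sum_i(-1)^{|w_i|}w^i\otimes w_i$. Put $p_{ab}=\sum_iw_i(a)w^i(b)$. Since $\sum_i(w_i,w^i)=t$, we have $p_{ab}=p_{ba}+2tz_{ab}$. So the even elements
\begin{equation}\label{eq:q}
q_{ab}=\tfrac12(p_{ab}+p_{ba})=p_{ab}-t\,z_{ab}
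\end{equation}
are symmetric in $a$ and $b$. They span the copy of $S^2E$ that defines $Z$.

\begin{lemma}\label{lem:bracket}
We have $[q_{ab},q_{cd}]=2(z_{bc}q_{ad}+z_{ac}q_{bd}+z_{bd}q_{ac}+z_{ad}q_{bc})$.
\end{lemma}

\begin{proof}
For $x\in W$ we have $x=\sum_i(w^i,x)w_i=\sum_i(-1)^{|w_i|}(w_i,x)w^i$. The Leibniz rule therefore gives $[p_{ab},x(c)]=2z_{bc}\,x(a)+2z_{ac}\,x(b)$, and then
\[
[p_{ab},p_{cd}]=2(z_{bc}p_{ad}+z_{ac}p_{bd}+z_{bd}p_{ca}+z_{ad}p_{cb}).
\]
Substitute \eqref{eq:q} and use $z_{bc}z_{ad}+z_{ac}z_{bd}+z_{bd}z_{ca}+z_{ad}z_{cb}=0$.
\end{proof}

By PBW, the $q_{ab}$ with $a\le b$ are linearly independent over $P$. By the lemma they span a Lie algebra $\fs$ over $P$, which acts on $\rU$ by right multiplication. Let $\bK_\bullet=\rU\otimes_P\bigwedge^\bullet_P\fs$ be the Chevalley--Eilenberg complex, with differential
\begin{align*}
u\otimes s_1\wedge\cdots\wedge s_k\mapsto{}&\sum_i(-1)^{i-1}us_i\otimes s_1\wedge\cdots\widehat{s_i}\cdots\wedge s_k\\
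&+\sum_{i<j}(-1)^{i+j}u\otimes[s_i,s_j]\wedge s_1\wedge\cdots\widehat{s_i}\cdots\widehat{s_j}\cdots\wedge s_k .
\end{align*}
Then $\rH_0(\bK)=Z$. The complex is $G\times\GL(E)$-equivariant, and each of its $\GL(E)$-weight spaces is finite-dimensional.

\subsection{Reduction modulo 2}

Put $h_k=\dim S^kV-\dim S^{k-2}V$.

\begin{proposition}\label{prop:mod2}
Suppose that $t$ is odd. Then $\bK$ is acyclic and $\dim Z_\lambda=h_{\lambda_1}\cdots h_{\lambda_n}$. Moreover, the map
\[
V^{\otimes n}\to Z_{(1^n)},\qquad y_1\otimes\cdots\otimes y_n\mapsto y_1(1)\cdots y_n(n)
\]
is an isomorphism.
\end{proposition}

\begin{proof}
Choose an orthonormal basis of $W_{\bar0}$, a symplectic basis of $W_{\bar1}$, and a homogeneous basis of $W^\perp$ with integral Gram matrix. Together they form a basis $x_1,x_2,\dots$ of $V$. As $t$ is odd, $W_{\bar0}\neq0$, and we may take $x_1\in W_{\bar0}$.

Let $R=\bZ_{(2)}$, and let $\rU_R$ be the $R$-span of the PBW monomials in the $x_i(a)$ and $z_{ab}$. The commutation relations have integer coefficients, and $x_i(a)^2=0$ when $x_i$ is odd. So $\rU_R$ is a subring, and it contains the $q_{ab}$. By Lemma~\ref{lem:bracket}, we get an $R$-form $\bK_R$ of $\bK$. Each of its weight spaces is a bounded complex of finite free $R$-modules.

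All brackets are divisible by $2$, so
\[
\rU_R/2=\bF_2[x_i(a),\,z_{ab}\ (a<b)]\big/\big(x_i(a)^2: x_i\text{ odd}\big)
\]
is commutative. The second sum in the differential vanishes modulo $2$ by Lemma~\ref{lem:bracket}. Hence $\bK_R/2$ is the Koszul complex on the $q_{ab}$, $a\le b$.

Since $t$ is odd, $q_{ab}\equiv p_{ab}+z_{ab}$ for $a<b$. These elements form a regular sequence, and dividing by them eliminates the variables $z_{ab}$. The remaining element $q_{aa}=p_{aa}$ involves only the variables $x_i(a)$, and it is monic of degree $2$ in the polynomial variable $x_1(a)$. So the whole sequence is regular. Its quotient has dimension $h_{\lambda_1}\cdots h_{\lambda_n}$ in weight $\lambda$, and the monomials $x_{i_1}(1)\cdots x_{i_n}(n)$ form a basis in weight $(1^n)$.

A bounded complex of finite free modules over a local ring that is acyclic over the residue field is itself acyclic, and its $\rH_0$ is free. By Nakayama's lemma, any lift of a basis of the reduction of $\rH_0$ is a basis. Apply this to each weight space of $\bK_R$ and tensor with $\bC$.
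\end{proof}

We identify $A_k^*$ with the space $\cH_k\subseteq V^{\otimes k}$ of supersymmetric tensors that are killed by contracting two adjacent factors with the form. Write $\cH_\lambda=\cH_{\lambda_1}\otimes\cdots\otimes\cH_{\lambda_n}$.

The assignment $E\mapsto Z_{V,W,E}$ is a polynomial functor. Let $Y_d$ be the weight $(1^d)$ space of $Z_{V,W,\bC^d}$. When $t$ is odd, Proposition~\ref{prop:mod2} identifies $Y_d$ with $V^{\otimes d}$, $G$-equivariantly. This gives an action of $\fS_d$ on $V^{\otimes d}$, which is not the usual one.

\begin{theorem}\label{thm:weights}
Suppose that $t$ is odd, and let $\lambda$ be a weight of size $d$.
\begin{enumerate}
\item We have $Y_d^{\fS_\lambda}=\cH_\lambda$. Hence $Z_\lambda\cong\cH_\lambda$ as $G$-representations.
\item If $d=k+l$, the subgroup $\fS_l$ permuting the last $l$ letters acts on $Y_d=V^{\otimes k}\otimes Y_l$ through its action on $Y_l$.
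\end{enumerate}
\end{theorem}

\begin{proof}
(1) For $\sum x\otimes y\in\cH_2$ we have, in $\rU$,
\[
\sum x(a+1)\,y(a)=\sum(-1)^{|x||y|}y(a)\,x(a+1)+2\sum(x,y)\,z_{a+1,a}=\sum x(a)\,y(a+1).
\]
So every adjacent transposition in $\fS_\lambda$ fixes $\cH_\lambda$ pointwise, and $\cH_\lambda\subseteq Y_d^{\fS_\lambda}$. By \eqref{eq:polar} and Proposition~\ref{prop:mod2}, the right side has dimension $\prod_ah_{\lambda_a}$. The left side has at least this dimension, since $A_k$ is the cokernel of a map $S^{k-2}V^*\to S^kV^*$. So they are equal.

(2) Map $Y_l$ to $Z_{V,W,\bC^d}$ by including $\bC^l$ as the last $l$ coordinates. The identification $V^{\otimes k}\otimes Y_l=Y_d$ sends $y_1\otimes\cdots\otimes y_k\otimes\eta$ to $y_1(1)\cdots y_k(k)\,\eta$. The group $\fS_l$ acts compatibly with the left module structure and fixes each $y_a(a)$ with $a\le k$.
\end{proof}

\subsection{The functor $\Phi$}

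\begin{proof}[Proof of Theorem A]
The isomorphism in (1) is Theorem~\ref{thm:weights}(1). If $W=V$, the form identifies $Z_{V,V,\bC}$ with $A$, so the case $n=1$ gives $A_k\cong A_k^*$.

For (2), identify $Y_d^*$ with $A_1^{\otimes d}$. For $F$ of degree $d$, define
\[
\Phi(F)=(Y_d^*\otimes F^{(d)})_{\fS_d},
\]
and extend to direct sums. This functor is exact. By the dual of Theorem~\ref{thm:weights}(1), taking $\fS_\lambda$-coinvariants of $Y_d^*$ is the multiplication map $A_1^{\otimes d}\to A_{\lambda_1}\otimes\cdots\otimes A_{\lambda_n}$. If $F$ has degree $l$, then Frobenius reciprocity and Theorem~\ref{thm:weights}(2) give isomorphisms, natural in $F$,
\begin{equation}\label{eq:free}
\Phi(S^k\otimes F)=(Y_{k+l}^*\otimes F^{(l)})_{\fS_k\times\fS_l}=(A_k\otimes Y_l^*\otimes F^{(l)})_{\fS_l}=A_k\otimes\Phi(F).
\end{equation}

Both $\Phi(S^j\otimes S^k\otimes F)$ and $\Phi(S^{j+k}\otimes F)$ are quotients of $A_1^{\otimes(j+k+l)}\otimes F^{(l)}$, and the product $S^j\otimes S^k\to S^{j+k}$ induces the natural surjection between them. Under \eqref{eq:free}, this surjection is the multiplication $A_j\otimes A_k\otimes\Phi(F)\to A_{j+k}\otimes\Phi(F)$. So for any $S$-module $M$, the maps $A_k\otimes\Phi(M)=\Phi(S^k\otimes M)\to\Phi(M)$ define an $A$-module structure, functorially in $M$. For $M=S\otimes F$ it is the free module $A\otimes\Phi(F)$.

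Finally, \eqref{eq:free} gives $\Phi(S^{\lambda_1}\otimes\cdots\otimes S^{\lambda_n})=A_{\lambda_1}\otimes\cdots\otimes A_{\lambda_n}$. The classical Jacobi--Trudi identity then yields $[\Phi(\bS_\lambda)]=s^A_\lambda$.
\end{proof}

Thus the Jacobi--Trudi structure on $A$ is the graded dual of $Z_{V,W,E^*}$, namely $\bigoplus_\lambda\Phi(\bS_\lambda)\otimes\bS_\lambda E$. The compatibility between different $n$ that \cite{SV2} requires follows from Theorem~\ref{thm:weights}(2), after reversing the order of the factors.

\section{Symmetry}\label{sec:sym}

\subsection{Sharpness}

\begin{proof}[Proof of Theorem B]
(1) The form is nondegenerate on the fixed space $V_{\bar0}^T$. If that space is nonzero, take $W$ to be a non-isotropic line in it and apply Theorem A.

Conversely, let $x_1,\dots,x_N$ be the weights of $T$ on $V_{\bar0}$ and let $\dim V_{\bar1}=2k$. The character of $A$ is $(1-u)(1+u)^{2k+1}/\prod_i(1-x_iu)$. For the rectangle $\lambda=((2k+2)^N)$, formula \eqref{eq:factor} gives
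\[
s^A_\lambda=\prod_{i=1}^N(x_i-1)(x_i+1)^{2k+1}.
\]
This vanishes at the identity. If it is an actual character, it must be zero, and so some $x_i$ is trivial.

If $\dim V$ is even, a maximal torus of $\bO(V_{\bar0})$ fixes no nonzero vector of $V_{\bar 0}$. If $\dim V$ is odd, take $W=V$ in Theorem A. This proves the second assertion.

(2) Let $n\le m$ and $W=V$. Filter $\bK$ by giving the $x(a)$ degree $1$, the $z_{ab}$ degree $0$, and the generators of $\fs$ degree $2$. The associated graded complex is the Koszul complex over $S^\bullet(V\otimes E)\otimes P$ on the images of the $p_{ab}$, $a\le b$. Their zero locus in $(V\otimes E)^*$ consists of the $n$-tuples of vectors that span an isotropic subspace. The tuples that span one of dimension $k$ form a set of dimension $k(2m-k)-\binom{k+1}2+kn$. This increases with $k$ for $k\le n$, and equals $2mn-\binom{n+1}2$ at $k=n$. So the sequence is regular and $\bK$ is acyclic. Writing $u_1,\dots,u_n$ for the weights of $E$, we obtain
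\[
[Z]=[S^\bullet(V\otimes E)]\,\frac{\prod_{a\le b}(1-u_au_b)}{\prod_{a<b}(1-u_au_b)}=\prod_{a=1}^n\sum_k[A_k]u_a^k .
\]
Since $\bO(V)$ is reductive, $Z$ has the required weight spaces.

Now let $n>m$ and consider
\[
s^A_{(2^{m+1})}=(e^A_{m+1})^2-e^A_me^A_{m+2},\qquad\text{where }e^A_k=\textstyle\sum_{i\ge0}[\bigwedge^{k-2i}V].
\]
All weights of $\bigwedge^\bullet V$ have coordinates at most $1$. The weight $\omega=(1^m)$ occurs exactly once, in $\bigwedge^mV$. It therefore occurs once in $e^A_m$, once in $e^A_{m+2}$, and not at all in $e^A_{m+1}$. So $2\omega$ has multiplicity $-1$ in $s^A_{(2^{m+1})}$, which is not a character.
\end{proof}

\subsection{The orthosymplectic conjecture}

Let $U=\bC^{2m|1}$ have a nondegenerate super skew-symmetric form $\omega$, and put $C=\bigwedge^\bullet U/(\omega)$. In \cite[\S7.2]{SV1}, the space $\fg'_{U,E}=(U\otimes E)\oplus S^2E$ is given the bracket $[u\otimes e,u'\otimes e']=\omega(u,u')ee'$, and $Z'_{U,E}$ is the quotient of its enveloping algebra by the left ideal generated by $\bigwedge^2E\subset S^2(U\otimes E)$. It is conjectured there that $Z'_{U,E}\cong C^{\otimes n}$, where $n=\dim E$.

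This fails already for $n=1$: the ideal is then zero, while $C$ is finite-dimensional. The remedy is to change either the parity of $E$ or the algebra on the right.

\begin{corollary}\label{cor:conj}
For all $m$ and $n$ there are $\mathbf{SpO}(U)$-equivariant graded isomorphisms, up to parity,
\[
Z'_{U,\Pi E}\cong C^{\otimes n},\qquad Z'_{U,E}\cong\rU(\fg'_{U,\bC})^{\otimes n}.
\]
Their Hilbert series are $(1+u)^{(2m+1)n}$ and $(1-u)^{-(2m+1)n}$, respectively.
\end{corollary}

\begin{proof}
The space $V=\Pi U$ has a nondegenerate supersymmetric form and dimension $1|2m$, and $A\cong C$ up to parity. We have $V\otimes\Pi E\cong U\otimes E$, $\bigwedge^2(\Pi E)\cong S^2E$ and $S^2(\Pi E)\cong\bigwedge^2E$. These identifications match the brackets and the generators of the ideals, up to nonzero scalars. Hence $Z'_{U,E}\cong Z_{V,V,\Pi E}$ and $Z'_{U,\Pi E}\cong Z_{V,V,E}$. The first claim is now Theorem A(1).

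Replacing $E$ by $\Pi E$ transposes Schur functors, and so exchanges complete and elementary symmetric functions. The weight $\lambda$ space of $Z'_{U,E}$ therefore has class $e^A_{\lambda_1}\cdots e^A_{\lambda_n}$. Taking $n=1$ shows that $e_k^A$ is the class of the degree $k$ part of $Z'_{U,\bC}=\rU(\fg'_{U,\bC})$. The second claim follows because finite-dimensional representations of $\mathbf{SpO}(2m|1)$ are semisimple \cite[Corollary 2.33]{CW}. The Hilbert series follow from that of $C$ and from PBW.
\end{proof}

\section{Betti tables over quadrics}\label{sec:betti}

In this section $V$ is purely even of dimension $r+1\ge2$, the quadric $q$ is nonzero, and $\Phi$ is the functor attached to a non-isotropic line $W$. The ring $A$ is Cohen--Macaulay of dimension $r$, with Hilbert series $(1+u)/(1-u)^r$. Hence $\dim\Phi(\bS_\lambda)=s_\lambda(1^r|1)$, and
\begin{equation}\label{eq:nonzero}
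\Phi(\bS_\lambda)\neq0\iff\lambda_{r+1}\le1 .
\end{equation}
All $A$-modules are finitely generated and graded. We write $\beta(M)$ for the table of numbers $\beta_{i,j}(M)=\dim\operatorname{Tor}_i^A(M,\bC)_j$.

\subsection{Pure resolutions}\label{ss:pure}

Let $\cT$ be the space of real tables $b=(b_{i,j})_{i\ge0,\,j\in\bZ}$ that have finitely many nonzero entries for each $i$ and satisfy $b_{i+1,j+1}=b_{i,j}$ for $i>r$. We use the following \defi{coordinates} on $\cT$, arranged in $r+1$ ordered blocks. For $i<r$, block $i$ consists of the $b_{i,j}$, ordered by $j$. Block $r$ consists of
\[
\mathsf u_j=b_{r+1,j+1},\qquad\mathsf v_j=b_{r,j}-b_{r+1,j+1},
\]
in the order $\dots,\mathsf u_j,\mathsf v_j,\mathsf u_{j+1},\dots$. We write $b\ge0$ if all coordinates of $b$ are nonnegative.

\begin{lemma}
For every module $M$ we have $\beta(M)\in\cT$ and $\beta(M)\ge0$.
\end{lemma}

\begin{proof}
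The $r$th syzygy of $M$ is the sum of a free module and a module $N$ that is zero or maximal Cohen--Macaulay without free summands. By \cite[\S6]{Ei}, the minimal resolution of $N$ comes from a graded matrix factorization $F_0(-2)\to F_1\to F_0$ of $q$ over the polynomial ring. Both maps are injections between free modules of equal rank, with entries in the maximal ideal.

Let $a_1\le a_2\le\cdots$ and $a'_1\le a'_2\le\cdots$ be the degrees of the generators of $F_0$ and $F_1$. The first $k$ generators of $F_1$ map into the span of the generators of $F_0$ of degree less than $a'_k$, so $a_k<a'_k$. Likewise $a'_k<a_k+2$. Hence $F_1\cong F_0(-1)$, and $\beta(M)\in\cT$. The coordinates $\mathsf u_j$ and $\mathsf v_j$ count the degree $j$ generators of $N$ and of the free summand.
\end{proof}

Call a degree sequence $\bd$ \defi{allowed} if $d_{r+1}-d_r\le2$ and $d_{i+1}-d_i=1$ for all $i>r$. An allowed sequence selects one coordinate in each block: $b_{i,d_i}$ for $i<r$, and then $\mathsf u_{d_r}$ if $d_{r+1}=d_r+1$, or $\mathsf v_{d_r}$ if $d_{r+1}=d_r+2$. We compare sequences termwise. This agrees with comparing the selected coordinates block by block.

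\begin{proposition}\label{prop:pure}
For each allowed $\bd$ there is a finite length module $M_\bd$, vanishing in degrees greater than $\rho(\bd)$, whose table $\pi(\bd)=\beta(M_\bd)$ is nonzero in exactly the coordinates selected by $\bd$.
\end{proposition}

\begin{proof}
Apply $\Phi$ to the complex of Proposition~\ref{prop:EFW}. By Theorem A we get a free resolution with terms $A(-d_i)\otimes\Phi(\bS_{\alpha(i)})$. It is minimal because the $d_i$ increase, and its $\rH_0$ vanishes in degrees greater than $\rho(\bd)$.

We have $\alpha(i)_{r+1}=0$ for $i\le r$ and $\alpha(i)_{r+1}=d_{r+1}-d_r$ for $i>r$. By \eqref{eq:nonzero}, the terms with $i\le r$ are nonzero, and if $d_{r+1}=d_r+2$ then all later terms vanish. If $d_{r+1}=d_r+1$, then $\alpha(r)$ has exactly $r$ rows and $\alpha(i)=(\alpha(r),1^{i-r})$ for $i\ge r$. By \eqref{eq:factor}, the ranks are then constant for $i\ge r$, so $\mathsf v_{d_r}=0$.
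\end{proof}

We also use \defi{short} sequences $\bd=(d_0<\cdots<d_c,\infty,\infty,\dots)$, where $0\le c<r$. The ring $A$ is free over the polynomial ring generated by $c$ elements of a linear system of parameters. Over that ring, \cite[Theorem 3.2]{EFW} gives a finite length module with a pure resolution in degrees $(d_0,\dots,d_c)$. Extending scalars gives a Cohen--Macaulay $A$-module of codimension $c$, whose table we call $\pi(\bd)$. Its entries $b_i=b_{i,d_i}$ are determined up to scale by the Herzog--K\"uhl equations
\begin{equation}\label{eq:HK}
\sum_{i=0}^c(-1)^ib_id_i^k=0\qquad(0\le k<c).
\end{equation}
This completes the construction of the modules in Theorem C. The partial order in that theorem is the termwise order on allowed and short sequences.

\subsection{Inequalities}

\begin{proposition}\label{prop:ineq}
Let $\bff$ be allowed, and suppose that $f_{\tau+1}=f_\tau+1$ for some $0\le\tau<r$. There is a function $\chi\colon\bZ\to\bZ$, vanishing for large arguments, such that $\chi$ and the functional
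\[
L(b)=\sum_{i\ge0}(-1)^i\sum_{j\le f_i}\chi(j)\,b_{i,j}
\]
on $\cT$ have the following properties.
\begin{enumerate}
\item $\chi(f_i)=0$ for $i\ne\tau,\tau+1$, and $(-1)^\tau\chi(f_{\tau+1})>0$.
\item $L(\beta(M))\ge0$ for every module $M$.
\item $L(\pi(\bd))=0$ for every allowed $\bd\le\bff$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $g_1<g_2<\cdots$ be the sequence $\bff$ with $f_\tau$ and $f_{\tau+1}$ removed. Then $g_i=a+i$ for $i\ge r$, where $a=\rho(\bff)+1$. Apply $\Phi$ to the complex of Proposition~\ref{prop:bott}, and call the result $\bB$ again. It is a bounded complex of finite free $A$-modules, with $\bB^k$ generated in degree $-a-k$. By exactness of $\Phi$, we have $\rH^k(\bB)_{-j}=0$ unless $g_k<j<g_{k+1}$. Put
\[
\chi(j)=\sum_k(-1)^k\dim\rH^k(\bB)_{-j}.
\]

(1) Clearly $\chi(g_i)=0$. Since $g_\tau<f_{\tau+1}<g_{\tau+1}$, we have $(-1)^\tau\chi(f_{\tau+1})=\dim\Phi(\bS_\mu)$ for the partition $\mu$ given by Proposition~\ref{prop:bott}. As $\tau<r$, we have $\mu_{r+1}=\lambda_r=a+r-g_r=0$. Now use \eqref{eq:nonzero}.

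(2) Let $\bF$ be the minimal free resolution of $M$. Let $\bT$ be the part of internal degree $0$ in $\bF\otimes_A\bB$, with $\bF_i\otimes\bB^k$ in homological degree $i-k$. This complex is finite-dimensional, because $\bB_{-j}=0$ for large $j$. It is quasi-isomorphic to $(M\otimes_A\bB)_0$, so $\rH_\ell(\bT)=0$ for $\ell>0$.

Filter $\bT$ by the degree $j$ of the generators of $\bF$. Since $\bF$ is minimal, the associated graded complex has only the differential of $\bB$. Cancel the acyclic summands of the associated graded by Gaussian elimination. We obtain a complex $\bT'$ with the same homology as $\bT$, with terms
\[
\bT'_\ell=\bigoplus_j\bT'_{\ell,j},\qquad\bT'_{\ell,j}=\bigoplus_{i-k=\ell}\operatorname{Tor}^A_i(M,\bC)_j\otimes\rH^k(\bB)_{-j},
\]
and with a differential that strictly lowers $j$. In particular, it maps $\bT'_{1,\le f_{\tau+1}}$ into $\bT'_{0,\le f_\tau}$. By exactness in positive degrees,
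\begin{equation}\label{eq:euler}
\sum_{\ell\ge2}(-1)^\ell\dim\bT'_\ell=\dim\ker(\bT'_1\to\bT'_0)\ge\dim\bT'_{1,\le f_{\tau+1}}-\dim\bT'_{0,\le f_\tau}.
\end{equation}

It remains to compare this with $L$. Suppose that $g_k<j<g_{k+1}$. The number of terms of $\bff$ that are less than $j$ is $k$, $k+1$ or $k+2$, according as $j\le f_\tau$, $j=f_{\tau+1}$ or $j>f_{\tau+1}$. In these three cases, the condition $j\le f_i$ is therefore equivalent to $i-k\ge0$, $i-k\ge1$ and $i-k\ge2$, respectively. So $L(\beta(M))$ is the left side of \eqref{eq:euler} minus the right side.

(3) Take $M=M_\bd$. Every nonzero $\beta_{i,j}$ has $j\le f_i$, so $L(\pi(\bd))$ is the Euler characteristic of $\bT$, and hence of $(M_\bd\otimes_A\bB)_0$. The $k$th term of the latter is a sum of copies of $(M_\bd)_{a+k}$. This is zero because $\rho(\bd)\le\rho(\bff)<a$.
\end{proof}

\subsection{The decomposition}

Fix a nonzero module $M$. Let $e$ be any integer such that $\beta_{i,j}(M)=0$ whenever $j-i\ge e-1$; all large integers qualify, since $\beta(M)\in\cT$. Write $\bar\pi(\bd)$ for $\pi(\bd)$ with the entries in positions $j-i\ge e$ set to zero.

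\begin{lemma}\label{lem:greedy}
There are allowed sequences $\bd^1<\cdots<\bd^s$ with $d^k_i\le e+i$, and numbers $\gamma_k>0$, such that $\beta(M)=\sum_k\gamma_k\bar\pi(\bd^k)$ and each $\bar\pi(\bd^k)$ is nonzero.
\end{lemma}

\begin{proof}
Let $b\ge0$ be a nonzero table with $\beta(M)-b\ge0$. Define $\bd(b)=(d_0,d_1,\dots)$ to be the sequence, not necessarily increasing, that selects the first nonzero coordinate of $b$ in each block. If block $i<r$ is zero, put $d_i=e+i$. If block $r$ is zero, put $d_i=e+i$ for all $i\ge r$. Then $d_i\le e+i$ for all $i$, and $b_{i,j}=0$ for $j<d_i$. Also $b_{i,d_i}>0$ whenever $i\le r$ and $d_i<e+i$.

Suppose that we have reached an expression
\[
\beta(M)=\sum_{k=1}^\ell\gamma_k\bar\pi(\bd^k)+b,
\]
with $\gamma_k>0$, with $b\ge0$ nonzero, and with allowed sequences $\bd^1<\cdots<\bd^\ell<\bd:=\bd(b)$. We start with $\ell=0$.

We claim that $\bd$ is strictly increasing. If not, let $\tau$ be the largest index with $d_\tau\ge d_{\tau+1}$; then $\tau<r$. Define $f_i=d_i$ for $i>\tau$, and $f_i=\min(d_i,f_{i+1}-1)$ for $i=\tau,\dots,0$. Then $\bff$ is allowed and is the largest strictly increasing sequence with $\bff\le\bd$. In particular $\bd^k\le\bff$ for all $k$. Moreover,
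\begin{equation}\label{eq:stuck}
f_\tau+1=f_{\tau+1}=d_{\tau+1}\le d_\tau\le e+\tau .
\end{equation}

Let $L$ be the functional of Proposition~\ref{prop:ineq}, so that $L(\pi(\bd^k))=0$. An entry removed in passing to $\bar\pi(\bd^k)$ lies in position $(i,e+i)$ with $d^k_i=f_i=e+i$. By \eqref{eq:stuck} we have $i\ne\tau,\tau+1$, so $\chi(f_i)=0$. Hence $L(\bar\pi(\bd^k))=0$ as well, and $L(b)=L(\beta(M))\ge0$.

On the other hand, an entry $b_{i,j}$ contributes to $L(b)$ only if $j=d_i=f_i$ and $\chi(f_i)\ne0$. Since $f_\tau<d_\tau$, this leaves only $i=\tau+1$. By \eqref{eq:stuck} that entry is positive, so
\[
L(b)=(-1)^{\tau+1}\chi(f_{\tau+1})\,b_{\tau+1,f_{\tau+1}}<0 .
\]
This contradiction proves the claim.

Thus $\bd$ is allowed. The nonzero coordinates of $\bar\pi(\bd)$ are exactly the first nonzero coordinates of the nonzero blocks of $b$. Put $\bd^{\ell+1}=\bd$, and subtract from $b$ the largest multiple of $\bar\pi(\bd)$ that keeps $b\ge0$. This makes at least one more coordinate zero, so either $b$ becomes zero or $\bd(b)$ strictly increases. The process stops because $\beta(M)$ has finitely many nonzero coordinates.
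\end{proof}

\begin{proof}[Proof of Theorem C]
Each sequence in Lemma~\ref{lem:greedy} either satisfies $\bar\pi(\bd)=\pi(\bd)$, or has the form
\[
\bd=(d_0,\dots,d_c,e+c+1,e+c+2,\dots)\qquad\text{with }0\le c<r,\ d_c<e+c .
\]
In the second case, replace the tail by $\infty$'s. This gives a chain of allowed and short sequences that select only nonzero coordinates of $\beta(M)$. There are finitely many such chains, so one of them occurs for infinitely many $e$. Rescale each $\bar\pi(\bd^k)$ so that its coordinates sum to $1$. The coefficients are then bounded, so the coefficients and the tables converge along a subsequence $e\to\infty$.

We identify the limit in the second case. Let $b_0(e),\dots,b_c(e)$ be the rescaled entries, with limits $b_0,\dots,b_c$. Let $h$ be the Hilbert polynomial of $A$, which has degree $r-1$, and put
\[
Q_e(x)=\sum_{i=0}^c(-1)^ib_i(e)\,h(x-d_i).
\]
For large $e$ and $x=e+1,\dots,e+c$, the value $Q_e(x)$ is a multiple of $\dim(M_\bd)_x$, since the later terms of the resolution start in degree $e+c+1$. This dimension is zero because $\rho(\bd)=e$. So $Q_e$ has degree at most $r-1$ and has $c$ roots that tend to infinity. Its limit
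\[
\sum_i(-1)^ib_i\,h(x-d_i)=\sum_{k\ge0}\frac{(-1)^k}{k!}\Big(\sum_i(-1)^ib_id_i^k\Big)h^{(k)}(x)
\]
therefore has degree at most $r-1-c$. This forces the equations \eqref{eq:HK}. So the limit table is a positive multiple of $\pi(d_0,\dots,d_c,\infty,\dots)$. After discarding zero terms, we have written $\beta(M)=\sum_k\gamma_k\pi(\bd^k)$ along a chain, with real $\gamma_k>0$.

In any such expression, $\bd^1$ selects the first nonzero coordinate in each nonzero block of $\beta(M)$. At least one of these coordinates vanishes on all later tables in the chain. So $\gamma_1$ is the largest number with $\beta(M)-\gamma_1\pi(\bd^1)\ge0$. By induction, the expression is unique and its coefficients are rational.

Finally, suppose that $\pi(\bd)$ is a positive combination of tables $\pi(\bd')$. Each $\bd'$ selects only coordinates selected by $\bd$. So either $\bd'=\bd$, or $\bd'$ is a short truncation of $\bd$, whose module has larger dimension. The second case is impossible, because the Hilbert series depends linearly on the Betti table and Hilbert functions are nonnegative. Hence each $\pi(\bd)$ spans an extremal ray.
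\end{proof}

\begin{example}
Let $A=\bC[x,y,z,w]/(xy-zw)$, a quadric of even rank, and let $M=A/(x,z)$. The resolution of $M$ is linear, and its decomposition is
\[
(1,2,2,2,2,\dots)=\tfrac14(1,4,7,8,8,\dots)+\tfrac14(1,2,1,0,\dots)+\tfrac12(1,1,0,\dots).
\]
The tables on the right belong to the residue field and to the quotients of $A$ by two general linear forms and by one.
\end{example}

\section{Loose ends}\label{sec:loose}

\subsection{Complete intersections}

The reduction modulo $2$ also handles some rings with several quadratic relations.

\begin{proposition}
Let $q_1,\dots,q_c$ be quadrics on a vector space $V$. Suppose that there are vectors $w_1,\dots,w_c$ with $q_k(\sum_jy_jw_j)=y_k^2$ for all $k$. Then $A=S^\bullet(V^*)/(q_1,\dots,q_c)$ has a functor $\Phi$ as in Theorem A(2), with $G$ trivial.
\end{proposition}

\begin{proof}
Let $(-,-)_k$ be the bilinear form of $q_k$. Take $c$ central copies of $\bigwedge^2E$, with bracket $[x(a),y(b)]=2\sum_k(x,y)_kz^k_{ab}$. Let $Z$ be the quotient of the enveloping algebra by the left ideal generated by the elements $q^k_{ab}=w_k(a)w_k(b)-z^k_{ab}$. For fixed $k$ they satisfy Lemma~\ref{lem:bracket}, and for different $k$ they commute. So $\bK$ is defined as before.

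Let $R$ be a valuation ring of $\bC$ with residue characteristic $2$. Extend the $w_k$ to a basis of $V$, and scale the new vectors so that all Gram matrices have entries in $R$. Over the residue field, $\bK_R$ becomes the Koszul complex on the regular sequence consisting of the $w_k(a)w_k(b)-z^k_{ab}$ for $a<b$ and the $w_k(a)^2$. The $q_k$ also form a regular sequence, as they do so on the span of the $w_k$. Thus Proposition~\ref{prop:mod2} holds with $h_k=\dim A_k$. The rest of \S\ref{sec:Z} is unchanged, with $\cH_k$ the symmetric tensors killed by all $c$ contractions.
\end{proof}

After row reduction, the hypothesis holds for any linearly independent, simultaneously diagonalizable quadrics. We do not know whether it can be dropped.

\subsection{Other fields}

The map in Proposition~\ref{prop:mod2} is defined over any field of characteristic $0$, and that proposition can be checked over the algebraic closure, where the same proof applies. So Theorems A and C hold over every field of characteristic $0$. Our use of Schur functors and Bott's theorem is essential, and we have not proved Theorem C in positive characteristic.

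\end{document}
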